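\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\PP}{\mathbf P}
\newcommand{\FF}{\mathbf F}
\newcommand{\calO}{\mathcal O}
\newcommand{\calF}{\mathcal F}
\newcommand{\germ}{\mathfrak m}
\newcommand{\Th}{{\rm Th.}}
\numberwithin{equation}{section}

\begin{document}

\title{Smooth images of the projective plane in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every positive characteristic, we construct smooth surfaces with ample canonical bundle that are purely inseparable images of the projective plane, so that the problem of Remmert and Van de Ven has a negative answer there.
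\end{abstract}

\subjclass[2020]{Primary 14G17; Secondary 14J29, 14M20.}
\keywords{Remmert--Van de Ven problem, inseparable morphisms, foliations, surfaces of general type}
\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field and let $\varphi:\PP^n\rightarrow X$ be a finite surjective morphism onto a smooth projective variety over $k$. The problem of Remmert and Van de Ven \cite{RV} asks whether $X$ must be isomorphic to $\PP^n$. The answer is known to be yes in the following three situations:
\begin{enumerate}
\item[(P1)] The field $k$ has characteristic zero (Lazarsfeld \cite{Laz}).
\item[(P2)] More generally, $\varphi$ is separable \cite[V.3]{Kol}.
\item[(P3)] One has $n=2$ and the Frobenius morphism of $\PP^2$ factors through $\varphi$ (Bloch, Ganong--Russell \cite{GR}).
\end{enumerate}

Cases (P1) and (P2) rest on Mori's characterization of projective space \cite{Mori}, which is valid in all characteristics. Separability is used to carry the positivity of the tangent bundle from $\PP^n$ to $X$. Case (P3) suggests that this hypothesis might be unnecessary. To our knowledge, whether it can be removed has remained open in every odd characteristic, already for $n=2$.

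We show that it cannot be removed in any characteristic $p>0$. The plane has smooth purely inseparable images whose canonical bundle is ample, and of arbitrarily large degree. These surfaces have the same \'etale site as $\PP^2$. Hence they also rule out an \'etale analogue of Yau's theorem that a complex surface homotopy equivalent to $\PP^2$ is $\PP^2$ \cite{Yau}. As an application of the method, we obtain surfaces of general type with $c_2=0$ which contain no rational curve.

The idea is to pass through a singular surface. The inseparable cover $Y$ of $\PP^2$ given by $z^p=f$ is singular above the critical points of $f$. Dividing $Y$ by the vertical vector field $\partial_z$ removes the singularities, but only gives back $\PP^2$. We divide instead by the sum of a vertical field and the Hamiltonian field of $f$. This sum is still vertical at the singular points, which is enough to make the quotient smooth. The difficulty is that it must be $p$-closed, and we arrange this by choosing $f$ so that its Hamiltonian field has $p$-th power zero. In the appendix, we describe the resulting surface by a single equation.

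The principle that an infinitesimal quotient of a singular surface can be smooth goes back at least to Bombieri and Mumford \cite{BM}. The closest work known to us is the recent preprint \cite{Daff}, where a finite radicial morphism of smooth varieties is used to produce a $\mathcal D$-affine surface of general type in characteristic $2$. In view of it, we claim no priority for the existence of a counterexample when $p=2$. Our construction is the same for all $p$.

\subsection{Main Results}
From now on, $k$ is algebraically closed of characteristic $p>0$.

\begin{thm}\label{th plane}
For every integer $m\geq 3$ with $m\equiv 3 \pmod p$, there exists a smooth projective surface $X_m$ over $k$ with the following four properties:
\begin{enumerate}
\item[(X1)] There are finite, surjective, purely inseparable morphisms
\begin{equation}\label{eq sandwich}
\PP^2\longrightarrow X_m\longrightarrow \PP^2,
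\end{equation}
each of degree $p^2$.
\item[(X2)] The canonical bundle of $X_m$ is ample, and
\begin{equation}
K_{X_m}^2=\big((p^2-1)m-3p\big)^2.
\end{equation}
\item[(X3)] The surface $X_m$ is simply connected and has the $\ell$-adic Betti numbers of $\PP^2$. In particular $c_2(X_m)=3$.
\item[(X4)] The surface $X_m$ has a model over $\FF_p$ with exactly $q^2+q+1$ points over $\FF_q$, for every power $q$ of $p$.
\end{enumerate}
\end{thm}

\begin{rmk}
The surfaces are explicit. For instance, by Prop.~\ref{prop equation}, $X_3$ is the normalization of $\PP^2$ in the extension of $k(x,y)$ defined by
\[ h^{p^2}=x^p\big(1+y^{3p^2}\big)-y^{2p^2}\big(x^{3p-1}+y^{2p+1}\big). \]
By Noether's formula, $\chi(\calO_{X_3})$ equals $1$, $19$, $271$ for $p=2$, $3$, $5$. By (P3), no purely inseparable counterexample $\PP^2\rightarrow X$ has degree less than $p^2$.
\end{rmk}

Letting $m$ vary gives the following corollary:

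\begin{cor}
In every positive characteristic, $\PP^2$ maps onto infinitely many pairwise non-isomorphic smooth projective surfaces of general type. Moreover, $c_1^2$ is unbounded on simply connected minimal surfaces of general type with $c_2=3$.
\end{cor}

Our counterexamples have dimension $2$. We do not know whether $\PP^n$ has such images for $n\geq 3$.

\subsection{Application to surfaces with $c_2=0$}

Over $\mathbf C$, a surface of general type has $c_2>0$. In characteristic $p$ there are surfaces of general type with $c_2<0$, due to Raynaud \cite{Ray}, but Shepherd-Barron \cite{SB} proved that all such surfaces are uniruled. The next result shows that his theorem does not extend to $c_2=0$. It also contrasts with the theorem of Demailly, Hwang and Peternell \cite{DHP}, by which a smooth finite image of a complex abelian variety has an \'etale cover that is a product of an abelian variety and projective spaces.

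\begin{thm}\label{th abelian}
Let $E$ be a supersingular elliptic curve over $k$ and put $A=E\times E$. There exist a smooth projective surface $X$ with ample canonical bundle and finite, surjective, purely inseparable morphisms
\begin{equation}
A^{(1/p)}\longrightarrow X\longrightarrow A^{(p)},
\end{equation}
each of degree $p^2$, where the superscripts denote Frobenius twists. In particular $c_2(X)=0$ and $X$ contains no rational curve.
\end{thm}

\section{Preliminaries on foliations and inseparable covers}\label{sec prelim}

Let $U$ be a smooth variety of dimension $n+1$ over $k$. By a \emph{foliation} on $U$ we mean a line subbundle $\calF\subset T_U$ which is $p$-closed, i.e., $\xi^p$ is a section of $\calF$ whenever $\xi$ is. By Hochschild's formula, $(g\xi)^p-g^p\xi^p$ is a multiple of $\xi$ for every function $g$. As $T_U/\calF$ is locally free, it therefore suffices to check $p$-closedness for one generator on one dense open subset.

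The quotient $U'=U/\calF$ has the same topological space as $U$, and its structure sheaf consists of the functions killed by $\calF$. We use the following standard facts, see \cite{Eke} or \cite[Part I, Lecture III]{MP}.

\begin{thm}\label{th quotient}
The quotient $U'$ is a smooth variety. The natural map $\rho:U\rightarrow U'$ is finite and flat of degree $p$, and the relative Frobenius $U\rightarrow U^{(p)}$ factors through it. Moreover:
\begin{enumerate}
\item[(a)] At every closed point there are formal coordinates $s,u_1,\ldots,u_n$ on $U$ such that $\calF$ is generated by $\partial_s$ and the completed local ring of $U'$ is $k[[s^p,u_1,\ldots,u_n]]$.
\item[(b)] One has $\rho^*\omega_{U'}\cong\omega_U\otimes\calF^{1-p}$.
\end{enumerate}
\end{thm}

Now let $Z$ be a smooth projective surface, $L$ a line bundle on $Z$ and $f\in H^0(Z,L^p)$. The transition functions of $L^p$ are $p$-th powers, so $df$ is a well-defined section of $\Omega^1_Z\otimes L^p$. We assume that $df$ is not identically zero and denote its zero set by $\Gamma$.

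Let $\pi:T\rightarrow Z$ be the total space of $L$ and let $z$ be the tautological section of $\pi^*L$. Define the divisor $Y\subset T$ by the equation
\begin{equation}
\Phi:=z^p-f=0.
\end{equation}
Since $f$ is not a $p$-th power, $Y$ is integral. The map $Y\rightarrow Z$ is finite and purely inseparable of degree $p$. A local generator of $L$ turns $z$, $f$ and $\Phi$ into functions, and changing the generator multiplies $\Phi$ by the $p$-th power of a unit. Locally one has $\calO_Y=\calO_Z[f^{1/p}]\subset\calO_Z^{1/p}$. This gives a finite, purely inseparable morphism
\begin{equation}\label{eq root}
Z^{(1/p)}\longrightarrow Y
\end{equation}
of degree $p$.

\begin{dfn}\label{def adapted}
Let $N$ be a line bundle on $Z$. A foliation $\calF$ on an open neighborhood $U$ of $Y$ in $T$ is \emph{adapted to $f$, of weight $N$}, if it satisfies the following three conditions:
\begin{enumerate}
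\item[(Ad1)] One has $\calF\cong\pi^*N^{-1}|_U$.
\item[(Ad2)] The local sections of $\calF$ kill $\Phi$.
\item[(Ad3)] For every $P\in\Gamma$, the local sections of $\calF$ preserve the ideal of the fiber $\pi^{-1}(P)$.
\end{enumerate}
\end{dfn}

\section{The quotient by an adapted foliation}

We keep the notation of \S\ref{sec prelim} and suppose that $\calF$ is adapted to $f$, of weight $N$. By (Ad2), the local equations $\Phi$ are functions on $U'$. They differ by $p$-th powers of units, so they define a Cartier divisor
\[ X\subset U' \quad\text{with}\quad \rho^*X=Y. \]
By base change, $\rho:Y\rightarrow X$ is finite, flat and purely inseparable of degree $p$. In particular $X$ is integral. The following lemma is the heart of the construction.

\begin{lem}\label{lemma smooth}
The surface $X$ is smooth.
\end{lem}

\begin{proof}
Let $Q$ be a closed point of $Y$ and put $P=\pi(Q)$. Let $\germ$ and $\germ'$ be the maximal ideals of the completed local rings of $U$ and $U'$ at $Q$ and $\rho(Q)$. Since $U'$ is smooth, we have to show that $\Phi\notin\germ'^2$. If $P\notin\Gamma$, then $d\Phi=-df$ is non-zero at $Q$. Hence $\Phi\notin\germ^2$, and a fortiori $\Phi\notin\germ'^2$.

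Suppose $P\in\Gamma$. Let $I$ be the ideal of the fiber $\pi^{-1}(P)$ in $\widehat\calO_{U,Q}$. Replacing $z$ by $z-z(Q)$ and $f$ by $f-f(P)$ does not change $\Phi$. After this replacement,
\begin{equation}\label{eq local}
\germ=I+(z)\quad\text{and}\quad f\in I^2.
\end{equation}
Choose coordinates $s,u_1,u_2$ as in \Th~\ref{th quotient}(a), and denote by a bar the reduction map
\[ k[[s,u_1,u_2]]\longrightarrow k[[s]] \]
modulo $(u_1,u_2)$. This map commutes with $\partial_s$. By (Ad3), $\bar I$ is therefore a proper ideal of $k[[s]]$ which is stable under $d/ds$. Such an ideal is either zero or generated by $s^j$, with $j$ a positive multiple of $p$. Thus $\bar I\subset(s^p)$.

It now follows from \eqref{eq local} that $\bar z$ has order $1$ and that $\bar f\in(s^{2p})$. Consequently $\bar\Phi=\bar z^{\,p}-\bar f$ has order exactly $p$. On the other hand $\germ'=(s^p,u_1,u_2)$, so every element of $\germ'^2$ reduces into $(s^{2p})$. Hence $\Phi\notin\germ'^2$.
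\end{proof}

\begin{prop}\label{prop quotient}
The surface $X$ is smooth and projective, and there are finite, surjective, purely inseparable morphisms
\begin{equation}
Z^{(1/p)}\longrightarrow X\longrightarrow Z^{(p)},
\end{equation}
each of degree $p^2$. Put $M=\omega_Z\otimes(L\otimes N)^{p-1}$. Then $K_X^2=c_1(M)^2$, and $\omega_X$ is ample if $M$ is.
\end{prop}

\begin{proof}
The first morphism is the composite of \eqref{eq root} with $\rho$. The second is the restriction to $X$ of $U'\rightarrow U^{(p)}\rightarrow Z^{(p)}$. Its composite with $\rho:Y\rightarrow X$ is $Y\rightarrow Z\rightarrow Z^{(p)}$, which is finite and purely inseparable of degree $p^3$. The surface $X$ is proper, being the image of $Y$. So $X\rightarrow Z^{(p)}$ is finite and purely inseparable of degree $p^2$, and $X$ is projective. It is smooth by Lemma~\ref{lemma smooth}.

One has $\omega_T\cong\pi^*(\omega_Z\otimes L^{-1})$ and $\calO_T(Y)\cong\pi^*L^p$. Adjunction on $U'$, \Th~\ref{th quotient}(b) and (Ad1) give
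\begin{equation}
\rho^*\omega_X\cong\big(\omega_U\otimes\calF^{1-p}\otimes\calO_U(Y)\big)|_Y\cong\pi^*M|_Y.
\end{equation}
Both $Y\rightarrow X$ and $Y\rightarrow Z$ are finite and surjective of degree $p$. Therefore $pK_X^2=p\,c_1(M)^2$, and the ampleness of $M$ implies that of $\omega_X$.
\end{proof}

\section{An adapted foliation over the projective plane}\label{sec plane}

Let $Z=\PP^2$, with homogeneous coordinates $x,y,w$. Fix $m\geq3$ with $m\equiv3\pmod p$ and put $L=\calO(m)$. Then $T$ is the quotient of $(\mathbf A^3\smallsetminus\{0\})\times\mathbf A^1$ by the free action of $\mathbf G_m$ with weights $(1,1,1,m)$ on $(x,y,w,z)$. The integer $D=(p+1)m-3$ is divisible by $p$. Define
\begin{equation}\label{eq f}
f=w\,x^{pm-1}+w^{p-1}y^{p(m-1)+1}\in H^0(\PP^2,L^p),
\end{equation}
and set
\begin{equation}
a=w^{p-2}y^{p(m-1)},\qquad b=x^{pm-2},\qquad c=w^D+y^D.
\end{equation}
Consider the derivation
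\begin{equation}
\Xi=a\,\partial_x+b\,\partial_y+c\,\partial_z
\end{equation}
of $k[x,y,w,z]$. The forms $a$ and $b$ have degree $pm-2$, and $c$ has degree $(pm-3)+m$. So $\Xi$ raises weighted degrees by $pm-3$, and it induces a homomorphism
\begin{equation}\label{eq xi}
\xi:\pi^*\calO(3-pm)\longrightarrow T_T.
\end{equation}
Concretely, over the open set where a coordinate $v\in\{x,y,w\}$ is non-zero, the image of $\xi$ is generated by $v^{3-pm}\,\Xi$, acting on fractions of degree zero. Since $a$ and $b$ do not involve $z$, the map $\xi$ lifts the twisted vector field $\theta:\calO(3-pm)\rightarrow T_{\PP^2}$ induced by $a\,\partial_x+b\,\partial_y$.

\begin{lem}\label{lemma gradient}
One has $\Xi(z^p-f)=0$, and the zero set of $\theta$ is $\Gamma$. At every point of $\Gamma$, one has $f=0$ and $c\neq0$.
\end{lem}

\begin{proof}
Differentiating \eqref{eq f}, we find
\begin{equation}\label{eq cross}
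(f_x,\ f_y,\ f_w)=(-wb,\ wa,\ xb-ya).
\end{equation}
Hence $\Xi(f)=af_x+bf_y=0$, and of course $\Xi(z^p)=0$.

Because $p$ divides $\deg f$, Euler's relation reads $xf_x+yf_y+wf_w=0$. So $\Gamma$ is the common zero set of the three partial derivatives. The right-hand side of \eqref{eq cross} is the cross product of $(x,y,w)$ and $(a,b,0)$. It vanishes exactly when the second vector is a multiple of the first, that is, exactly at the zeros of $\theta$.

Let $P\in\Gamma$. If $w\neq0$ at $P$, then $a=b=0$, so $P=[0:0:1]$. There $f=0$ and $c=w^D\neq0$. If $w=0$ at $P$, then $f=0$ and $x^{pm-1}=ya$. This equation forces $y\neq0$, so $c=y^D\neq0$.
\end{proof}

\begin{lem}\label{lemma nilpotent}
One has $\Xi^p=0$.
\end{lem}

\begin{proof}
As $\Xi^p$ is a derivation, it suffices to evaluate it on the four variables. First, $\Xi(w)=0$. The form $a$ is the product of a power of $w$ and a $p$-th power, and $c$ is a $p$-th power because $p$ divides $D$. Hence $\Xi(a)=\Xi(c)=0$, so that $\Xi^2(x)=\Xi^2(z)=0$. Finally, $\Xi(y)=x^{p(m-1)}\cdot x^{p-2}$. Using $\Xi(x)=a$ and $\Xi(a)=0$, we obtain
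\[ \Xi^p(y)=x^{p(m-1)}\,a^{p-1}\Big(\frac{d}{dx}\Big)^{p-1}x^{p-2}=0. \qedhere \]
\end{proof}

\begin{prop}\label{prop adapted}
The map $\xi$ vanishes nowhere on $Y$. On the open set $U$ where it does not vanish, its image $\calF$ is a foliation adapted to $f$, of weight $\calO(pm-3)$.
\end{prop}

\begin{proof}
Let $Q\in Y$ and $P=\pi(Q)$. If $P\notin\Gamma$, then $\theta(P)\neq0$ by Lemma~\ref{lemma gradient}, so $\xi(Q)\neq0$. If $P\in\Gamma$, the same lemma gives $z=0$ and $c\neq0$ at $Q$. Then $(a,b,0,c)$ is not a multiple of the Euler vector $(x,y,w,mz)$, and again $\xi(Q)\neq0$. Thus $\calF$ is a line subbundle of $T_U$ satisfying (Ad1).

Where $w\neq0$, it is generated by $w^{3-pm}\,\Xi$. The $p$-th power of this derivation is zero, by Lemma~\ref{lemma nilpotent} and the equality $\Xi(w)=0$. So $\calF$ is $p$-closed.

The local equations of $Y$ are $(z^p-f)/v^{pm}$ for $v\in\{x,y,w\}$. They are killed by $\Xi$, which is (Ad2). Lastly, a vector field on $\PP^2$ which vanishes at $P$ preserves the ideal of $P$. Since $\xi$ lifts $\theta$ and $\theta$ vanishes on $\Gamma$, condition (Ad3) follows.
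\end{proof}

\begin{proof}[Proof of {\rm \Th~\ref{th plane}}]
Let $X_m$ be the surface attached by Prop.~\ref{prop quotient} to the foliation of Prop.~\ref{prop adapted}. The Frobenius twists of $\PP^2$ are isomorphic to $\PP^2$, which gives (X1). The line bundle $M$ has degree
\[ -3+(p-1)(m+pm-3)=(p^2-1)m-3p\ \geq\ 3(p^2-p-1)>0, \]
which gives (X2).

The morphism $X_m\rightarrow\PP^2$ is a universal homeomorphism, so it induces an equivalence of \'etale sites \cite[VIII, 1.1]{SGA4}. Since $c_2$ is the $\ell$-adic Euler characteristic, (X3) follows.

Both $f$ and $\Xi$ have coefficients in $\FF_p$, and taking the kernel of a derivation commutes with extension of the ground field. Hence $X_m$ and the morphism $X_m\rightarrow\PP^2$ are defined over $\FF_p$. A finite universal homeomorphism is bijective on points with values in a perfect field, whence (X4).
\end{proof}

\section{An adapted foliation over a supersingular abelian surface}

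Let $E$ be a supersingular elliptic curve with origin $O$. Let $\eta$ be a non-zero invariant differential on $E$ and let $\partial$ be the dual vector field. The Cartier operator kills $\eta$, so $\eta$ is locally exact. Since $E\smallsetminus\{O\}$ is affine, we may write $\eta=dt$, where $t$ is regular away from $O$. Let $e$ be the order of the pole of $t$. As $\partial(t)=1$, the derivation $\partial^p$ kills the separating element $t$ of $k(E)$. Therefore $\partial^p=0$.

Let $Z=A=E\times E$. For $i=1,2$, write $\eta_i$, $\partial_i$, $t_i$ for the corresponding objects on the $i$-th factor, and let $\Delta_i$ be the fiber of the $i$-th projection over $O$. Choose a very ample line bundle $H$ on $A$ such that, with $L=H^p$, both bundles $L(-e\Delta_i)$ are very ample. Take general sections
\[ \alpha\in H^0\big(A,L(-e\Delta_1)\big),\qquad \beta\in H^0\big(A,L(-e\Delta_2)\big), \]
and regard them as sections of $L$. Their divisors have no common component. The zeros along $\Delta_1$ and $\Delta_2$ cancel the poles of $t_1$ and $t_2$, so that
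\begin{equation}
f=\alpha^pt_1+\beta^pt_2\in H^0(A,L^p),\qquad df=\alpha^p\eta_1+\beta^p\eta_2.
\end{equation}
Hence $\Gamma$ is the finite set $\{\alpha=\beta=0\}$. Choose $\gamma\in H^0(A,H^{p+1})$ vanishing at no point of $\Gamma$. Then $\gamma^p$ is a section of $L^{p+1}$.

We trivialize $L$ only by $p$-th powers of local generators of $H$. The transition functions are then $p$-th powers. So $\partial_1$ and $\partial_2$ lift to vector fields on $T$ which kill the fiber coordinate $z$ in each such trivialization.

\begin{lem}\label{lemma abelian}
The local vector fields
\begin{equation}
\xi=\beta^p\,\partial_1-\alpha^p\,\partial_2+\gamma^p\,\partial_z
\end{equation}
generate a foliation on $T$ adapted to $f$, of weight $L^p$.
\end{lem}

\begin{proof}
A change of trivialization multiplies $z$, $\alpha$ and $\beta$ by a unit $u$, and $\gamma^p$ by $u^{p+1}$. It therefore multiplies $\xi$ by $u^p$. Since $\alpha$, $\beta$ and $\gamma$ have no common zero, the fields $\xi$ generate a line subbundle isomorphic to $\pi^*L^{-p}$, which is (Ad1).

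The derivations $\partial_1$, $\partial_2$, $\partial_z$ commute and have $p$-th power zero, and the coefficients of $\xi$ are $p$-th powers. Hence $\xi^p=0$. Next, $\xi(f)=\beta^p\alpha^p-\alpha^p\beta^p=0$, which gives (Ad2). Finally, $\xi$ sends every function pulled back from $A$ into the ideal $(\alpha^p,\beta^p)$, which gives (Ad3).
\end{proof}

\begin{proof}[Proof of {\rm \Th~\ref{th abelian}}]
Apply Prop.~\ref{prop quotient} to the foliation of Lemma~\ref{lemma abelian}. Here $M=L^{p^2-1}$ is ample, so $\omega_X$ is ample. The surface $X$ has the \'etale cohomology of $A^{(p)}$, so $c_2(X)=0$. It is finite over an abelian variety, so it contains no rational curve.
\end{proof}

\appendix
\section{An equation for the surface $X_m$}

We return to the setting of \S\ref{sec plane} and work in the chart $w=1$. Put
\begin{equation}
g(x,y)=x^p\big(1+y^{pD}\big)-y^{p^2(m-1)}\big(x^{pm-1}+y^{p(m-1)+1}\big).
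\end{equation}

\begin{prop}\label{prop equation}
The second morphism of \eqref{eq sandwich} identifies $X_m$ with the normalization of $\PP^2$ in the field obtained by adjoining a $p^2$-th root of $g$.
\end{prop}

\begin{proof}
The field $k(X_m)$ is a subfield of index $p$ in $k(Y)=k(x,y,z)$. It is killed by the non-zero derivation $\Xi$, so it equals the kernel of $\Xi$. The morphism in question corresponds to the inclusion $k(x^p,y^p)\subset k(X_m)$, which has degree $p^2$.

Let $h=cx-az$. Since $\Xi$ kills $a$ and $c$, one has $\Xi(h)=ca-ac=0$. Thus $h\in k(X_m)$. Moreover
\[ h^p=c^px^p-a^pf=g(x,y),\qquad\text{so}\qquad h^{p^2}=g(x^p,y^p). \]
The polynomial $g$ is not a $p$-th power, because $dg=-a^p\,df\neq0$. Hence $h$ has degree $p^2$ over $k(x^p,y^p)$, and it generates $k(X_m)$. As $X_m$ is smooth and finite over $\PP^2$, it is the normalization of $\PP^2$ in this field.
\end{proof}

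\end{document}
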